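\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\Kcal{\mathcal K}
\newcommand\Hcal{\mathcal H}
\newcommand\Bcal{\mathcal B}
\newcommand\Tcal{\mathcal T}
\newcommand\Ecal{\mathcal E}
\newcommand\dd{\mathrm d}
\newcommand\gh{\widehat g}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\bf Global stability of Kaluza-Klein monopole branes\\ and other spacetimes without a mass gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the nonlinear stability of $\RR^{1+n}\times Y$, with $Y$ a non-compact Ricci-flat manifold of bounded geometry, for the vacuum Einstein equations and for eleven-dimensional supergravity. Linear stability of $Y$ suffices when $n\geq5$, and a parallel spinor suffices when $n=4$. For $n=3$ we cover the resolved conifold and the $G_2$ metric on $S^3\times\RR^4$. In particular, the Kaluza-Klein monopoles of dimensions ten and eleven are stable. The masses of the perturbations accumulate at zero, and the proof rests on Klein-Gordon estimates which do not depend on the mass.
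\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Model problem and main result}

Let $(Y,\gamma)$ be a complete, connected, non-compact Ricci-flat manifold of dimension $d\geq4$. We assume bounded geometry: the injectivity radius is positive, and the curvature is bounded together with each of its derivatives. We study perturbations of
$$
\big(\RR^{1+n}\times Y,\ \gh=\eta+\gamma\big),\qquad \eta=\mathrm{diag}(-1,1,\dots,1),
$$
as a solution of
\begin{equation}\label{eq:model}
\begin{aligned}
\Ric(g)_{AB}&=\mathsf T_{AB}:=\tfrac1{12}F_{ACEP}F_B{}^{CEP}-\tfrac1{144}F_{CEPQ}F^{CEPQ}g_{AB},\\
\dd\star F+\tfrac12F\wedge F&=0,\qquad F=\dd\beta .
\end{aligned}
\end{equation}
If $1+n+d=11$, then $\beta$ is a three-form and \eqref{eq:model} is the bosonic part of supergravity. In all other dimensions we omit $\beta$, and \eqref{eq:model} means $\Ric(g)=0$. Greek indices refer to $\RR^{1+n}$, the indices $a,b,c$ to $Y$, and capital indices to the product. We write $D=(\del,\nabla)$ for the connection of $\gh$, and $r=|x|$ for $x\in\RR^n$.

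The unknown is $U=(h,\beta)$, where $h=g-\gh$. Write the second equation in \eqref{eq:model} as $\Ecal:=\dv_gF+c\star(F\wedge F)=0$, with $c$ a numerical constant, and set
$$
V^C=g^{AB}\big(\Gamma(g)^C_{AB}-\Gamma(\gh)^C_{AB}\big),\qquad
\lambda_{CE}=g^{AB}D_A\beta_{BCE}.
$$
We solve the reduced system
\begin{equation}\label{eq:reduced}
-2\Ric(g)+\mathcal L_Vg+2\mathsf T=0,\qquad \Ecal+\dd\lambda=0.
\end{equation}
Data $(U,\del_tU)\in H^\infty(\RR^n\times Y)$ are prescribed at $t=1$. We call them \emph{admissible} if the Einstein and Gauss constraints hold, $V=0$, and the pull-back of $\lambda$ to the initial slice vanishes. The last two conditions only fix the gauge quantities $\del_tg_{0A}$ and $\del_t\beta_{0AB}$.

The linearisation of \eqref{eq:reduced} is $(\Box-L)U=0$. Here $\Box=-\del_t^2+\Delta_x$, and $L$ is the Lichnerowicz Laplacian of $\gamma$ acting on the indices along $Y$. It is the Hodge Laplacian on forms, and
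$$
(Lk)_{ab}=-\nabla^c\nabla_ck_{ab}-2R_{acbe}k^{ce}
$$
on symmetric tensors. We say that $Y$ is \emph{linearly stable} if $L\geq0$, which is the case if $Y$ has a non-zero parallel spinor \cite{Wang,DWW}. The operator $M:=\sqrt L$ then plays the role of the mass. We consider three cases.
\begin{itemize}
\item[(A)] $n\geq5$, and $Y$ is linearly stable.
\item[(B)] $n=4$, and $Y$ has a non-zero parallel spinor.
\item[(C)] $n=3$, $Y$ has a non-zero parallel spinor, and for each $0<\theta<1/2$ the tensors on $Y$ of the types occurring in $U$ satisfy
\begin{equation}\label{eq:nash}
\|v\|_{L^{2d/(d-2)}}+\|\nabla v\|_{L^2}\leq C_\theta\|v\|_{H^1}^{1-\theta}\|Mv\|_{L^2}^\theta .
\end{equation}
\end{itemize}

Let $Z^I$ denote a product of translations $\del_\mu$ and Lorentz fields $x_\mu\del_\nu-x_\nu\del_\mu$, acting on Cartesian components. Put
$$
\kappa=\lfloor(n+3)/2\rfloor,\qquad w=2\kappa+2d+13,\qquad N=(2\kappa+1)w-1.
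$$
In the order $|I|$, a translation counts $1$ and a Lorentz field counts $w$. Thus $|I|\leq N$ allows at most $2\kappa$ Lorentz fields.

\begin{theorem}\label{thm:main}
Assume (A), (B) or (C). Let $\delta=0$ in case (A), and fix $0<\delta\leq1/100$ otherwise. There is $\eps_0>0$ with the following property. Suppose admissible data satisfy
\begin{equation}\label{eq:small}
\sum_{|I|\leq N}\Big(\sum_{j\leq N+1-|I|}\|D^jZ^IU\|_{L^2}+\|r\,\del_tZ^IU\|_{L^2}\Big)\Big|_{t=1}\leq\eps\leq\eps_0,
\end{equation}
where higher time derivatives are computed from \eqref{eq:reduced}. Then \eqref{eq:model} has a smooth solution with these data on $\{t\geq1\}$, and this solution is future causally geodesically complete. If $\Pi_m$ is the spectral projection of $M$ onto $[m,\infty)$, then, uniformly in $m\geq0$,
\begin{equation}\label{eq:unified}
\|\Pi_mU(t,x)\|_{L^2\cap L^\infty(Y)}\lesssim\frac{\eps\,t^\delta}{t^{(n-1)/2}+m\,t^{n/2}} .
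\end{equation}
In all three cases $|U|+|DU|\lesssim\eps t^{-6/5}$, and $U$ approaches a solution of the linearised system in the energy norm.
\end{theorem}

No symmetry is imposed on the data. In cases (A) and (B), bounded geometry is the only assumption on the ends of $Y$, and nothing is assumed about its trapped geodesics or the kernel of $L$. The difficulties are as follows.
\begin{itemize}
\item The spectrum of $M$ accumulates at zero. One cannot split $U$ into waves and Klein-Gordon fields with masses bounded below.
\item The energy controls $MU$ but not $U$, and the scaling vector field is not available.
\item The equations contain the curvature of $Y$ multiplied by $h^2$. For wave equations, such terms can cause blow-up from small data when $n\leq4$.
\item The operator $L$ can have an $L^2$ kernel, as it does on the Taub-NUT and Eguchi-Hanson spaces. These modes do not disperse along $Y$.
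\end{itemize}

\subsection*{Previous work and new ideas}

Penrose \cite{Penrose} argued that curved extra dimensions should be classically unstable. For compact $Y$ with a parallel spinor, Andersson, Blue, Wyatt and Yau \cite{ABWY} proved stability for the vacuum equations when $n\geq9$, with the decay rate $t^{-(n-2)/4}$. They left stability under the supergravity equations for future work. Huneau, Stingo and Wyatt \cite{HSW} treated $\RR^{1+3}\times S^1$ by separating the zero mode from the massive ones. Ettinger \cite{Ettinger} solved the three-form equation with the metric fixed and $Y$ compact.

For non-flat, non-compact $Y$, there is numerical evidence under symmetry for the five-dimensional monopole \cite{BCG}, and there are stability theorems for the Ricci flow \cite{DK}. We know of no earlier proof of nonlinear stability for the spacetimes listed in the next subsection, even in vacuum.

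Our starting point is Dong's work \cite{Dong} on Klein-Gordon equations with a mass $m\in[0,1]$. He bounds the $L^2$ norm of the solution itself, independently of $m$, by Duhamel's formula and Hardy's inequality. Using both flat and hyperboloidal slices, he then obtains the rate $(t+mt^{3/2})^{-1}$. Estimates which do not see the mass remain true when $m$ is replaced by the operator $M$, and this is how we do without a gap.

In the version of \cite{Dong2}, with Sobolev's inequality in place of Hardy's, this idea gives case (A). For (B) and (C) we add a structural result, Proposition \ref{prop:structure}: with a parallel spinor, every quadratic term carries a derivative $\del_\mu$, or an operator dominated by $M$, on one of its inputs or on its output. It follows from writing the Einstein-Hilbert action of $Y$ as a quadratic form in the derivative of a spinor. The system then behaves like a wave equation with nonlinearity $u\,\del u$, which has global small solutions for $n=4$ \cite{Hormander91}. In case (C), inequality \eqref{eq:nash} supplies almost one more dimension.

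Several other tools are borrowed. The decay estimates without scaling go back to Klainerman \cite{K85,K93}. The separate treatment of divergence terms follows Katayama \cite{Katayama}, and the use of a trace inequality in the $L^2$ estimate follows Li and Zhou \cite{LZ}. Slices which are hyperboloidal inside and flat outside were used by LeFloch and Ma \cite{LM}.

\subsection*{Some special internal spaces}

\paragraph{Monopoles and instantons.}
The multi-Taub-NUT spaces and the hyperk\"ahler ALE spaces are covered for all $n\geq4$. With Taub-NUT and $n=5,6$ one obtains the Kaluza-Klein monopoles of string theory and M-theory; the latter is the lift of the D6-brane.

\paragraph{Calabi-Yau threefolds.}
Case (B) gives the stability, in eleven-dimensional supergravity, of $\RR^{1+4}\times Y$ for every complete non-compact six-manifold $Y$ of bounded geometry with holonomy in $SU(3)$.

\paragraph{Four large dimensions.}
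Proposition \ref{prop:examples} verifies \eqref{eq:nash} for the resolved conifold \cite{CdO} and for the Bryant-Salamon $G_2$ metric on $S^3\times\RR^4$ \cite{BS}.

\medskip
Proposition \ref{prop:data} constructs data satisfying \eqref{eq:small} on the multi-Taub-NUT spaces and on all asymptotically conical spaces. Theorem \ref{thm:main} does not cover $n=3$ when $L$ has an $L^2$ kernel. Nor does it cover $n\leq2$, and in particular the five-dimensional monopole.

\subsection*{Organisation of the paper}

Section \ref{sec:pre} fixes the notation, and Section \ref{sec:linear} contains the linear estimates. The quadratic terms are analysed in Section \ref{sec:structure}, and the bootstrap argument occupies Section \ref{sec:boot}. Section \ref{sec:proof} completes the proof and treats the examples and the data.

\section{Notations and preliminaries}\label{sec:pre}

\subsection{Tensors on $Y$}

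We regard $U$ as a function of $(t,x)$ with values in tensors on $Y$, and use the Euclidean metric on Greek indices to define norms. The norm and inner product of $L^2(Y)$ are $\|\cdot\|_Y$ and $\langle\cdot,\cdot\rangle$. The notation $v*v'$ stands for a bilinear expression whose coefficients are independent of $(t,x)$ and bounded with all derivatives. The fields $Z$ commute with $\Box$ and with all operators on $Y$, and $[Z,\del]$ is a constant combination of translations.

By bounded geometry, Sobolev and elliptic estimates hold uniformly on balls of a fixed radius. Hence $H^d(Y)\subset L^\infty(Y)$, the operator $L$ is essentially self-adjoint, and
$$
\|v\|_{H^j(Y)}\simeq\|(1+M)^jv\|_Y .
$$
In case (C) we also have
\begin{equation}\label{eq:nash2}
\|\nabla^jv\|_{L^p(Y)}\lesssim\|v\|_{H^{j+d}}^{1-\theta}\|Mv\|_{H^{j+d}}^{\theta},\qquad \tfrac{2d}{d-2}\leq p\leq\infty .
\end{equation}
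Indeed, on each ball $\sup|\nabla^jv|$ is bounded by $\|v\|_{L^{2d/(d-2)}}+\|Lv\|_{H^{j+d-2}}$ on the doubled ball. Sum in $\ell^p$ over a covering of bounded multiplicity. Then use \eqref{eq:nash}, and note that $\|Lv\|_{H^{j+d-2}}$ is controlled by each of the two norms in \eqref{eq:nash2}. The exponent $p=d$ is allowed because $d\geq4$.

\subsection{Flat and hyperboloidal slices}

Take a smooth $0\leq\chi\leq1$, equal to $1$ on $[0,1]$ and to $0$ on $[\sqrt2,\infty)$. Define $\zeta$ by $\zeta(0)=1$ and $\zeta'(z)=\chi(z)z/\sqrt{1+z^2}$, and set
$$
\Kcal_T=\{1\leq t\leq T\zeta(r/T)\},\qquad
\Hcal_s=\{t=\sqrt{s^2+r^2},\ r\leq s\}.
$$
We have $1\leq\zeta\leq2$, $0\leq\zeta'\leq\sqrt{2/3}$ and $\zeta-z\zeta'>0$. So the upper boundaries of the sets $\Kcal_T$ form a uniformly spacelike foliation. Moreover $\zeta^2-z^2$ is non-increasing, and $\zeta(z)\geq z$ for $z\leq\sqrt2$. Within $\{t\geq1\}$ this has the following consequences.
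\begin{itemize}
\item With each point, $\Kcal_T$ contains its backward light cone and the points at the same time with larger $r$. If $r<t$ at that point, it also contains the points of the same hyperboloid $t^2-r^2=s^2$ with smaller $r$.
\item The set $\Kcal_T\cap\{r\leq t/\sqrt2\}$ is the union of the caps $\Hcal_s$ with $s\leq T$. There $dt\,dx\simeq ds\,dx$.
\item If a flat slice meets $\Kcal_T$, then its part $\{r\geq t\}$ lies in $\Kcal_T$.
\end{itemize}
We write $\|\cdot\|_t$ for the $L^2(dx)$ norm on the part of a flat slice lying in $\Kcal_T$, and $\|\cdot\|_{\Hcal_s}$ for the $L^2(dx)$ norm on $\Hcal_s$. The $L^2$ norm in $\omega=x/r\in S^{n-1}$ is $\|\cdot\|_\omega$. For tensors, these norms are applied to $\|\cdot\|_Y$.

\subsection{Useful inequalities}

The following standard inequalities hold for functions with values in any Hilbert space. The boosts $\Omega_i=t\del_i+x_i\del_t$ are tangent to the hyperboloids, where they equal $t$ times the coordinate derivatives. Rescaling the Sobolev inequality gives
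\begin{equation}\label{eq:sobH}
\sup_S t^{n/2}\|v\|_Y\lesssim\sum\|Z^Jv\|_{L^2(S,dx)},
\end{equation}
with the sum over products of at most $\kappa$ boosts. Here $S$ is either $\Hcal_s$ or an annulus $\{t=\sqrt{s^2+r^2},\ R/2\leq r\leq R\}$ with $R\geq s$.

The Sobolev inequality on $S^{n-1}$ and an integration in $r$ give, for $l=0,1$,
\begin{equation}\label{eq:sobR}
|x|^{n-1+l}\|v(x)\|_Y^2\lesssim\sum\int_{|x'|\geq|x|}|x'|^l\|Z^Jv(x')\|_Y^2\,dx',
\end{equation}
with the sum over products of at most $\kappa-1$ rotations and at most one spatial translation.

Finally, the Hardy, Sobolev and trace inequalities for $n\geq3$ read
\begin{equation}\label{eq:hardy}
\|r^{-1}\varphi\|_{L^2_x}+\|\varphi\|_{L^{2n/(n-2)}_x}+\sup_r r^{(n-2)/2}\|\varphi\|_\omega\lesssim\|\del_x\varphi\|_{L^2_x}.
\end{equation}

\subsection{The reduced equations}

We recall the identity (see for instance \cite[Section 2]{ABWY})
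\begin{equation}\label{eq:deturck}
\begin{aligned}
(-2\Ric(g)+\mathcal L_Vg)_{AB}={}&g^{CE}D_CD_Eh_{AB}+g^{-1}*g^{-1}*Dh*Dh\\
&-g^{CE}\gh^{PQ}\big(g_{AP}R_{BCQE}+g_{BP}R_{ACQE}\big).
\end{aligned}
\end{equation}
Here $R$ is the curvature of $\gh$, and the second term consists of contractions with universal coefficients. In $\dv_gF+\dd\lambda$, the second derivatives combine into $g^{AB}D_AD_B\beta$, up to curvature terms. With $H=g^{-1}-\gh^{-1}$, the system \eqref{eq:reduced} therefore becomes
\begin{equation}\label{eq:system}
(\Box-L)U=f,\qquad f=-D_A(H^{AB}D_BU)+\mathcal N(U,DU),
\end{equation}
where $\mathcal N$ is smooth near the origin and vanishes there to second order. This is a diagonal quasilinear wave system, to which the usual local theory applies.

\begin{lemma}\label{lem:gauge}
A solution of \eqref{eq:reduced} with admissible data and with $|h|$ small solves \eqref{eq:model}.
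\end{lemma}
\begin{proof}
The form $\Ecal=-\dd\lambda$ is closed. It is coclosed since $\dd(F\wedge F)=0$. On the initial slice its normal part vanishes by the Gauss constraint, and its pull-back vanishes because that of $\lambda$ does. Uniqueness for the Maxwell equations gives $\Ecal=0$.

The stress-energy tensor is then divergence free, so the Bianchi identity yields $\Box_gV+\Ric(V)=0$. Initially $V=0$, and the Einstein constraints give $\del_tV=0$. Hence $V=0$.
\end{proof}

\section{Unified decay results with an operator as the mass}\label{sec:linear}

In this section $n\geq3$ and $T\geq4$. We only use that $M$ is non-negative and self-adjoint, and the constants are independent of $M$ and $T$.

\subsection{The $L^2$ estimate}

Let $\Lambda=(-\Delta_x+M^2)^{1/2}$. For a function $G$ of $x$, put
\begin{equation}\label{eq:dual}
\|G\|_{-1}=\|\Lambda^{-1}G\|_{L^2}
=\sup\Big\{\Big|\int\langle G,\varphi\rangle\,dx\Big|:\ \|\del_x\varphi\|_{L^2}^2+\|M\varphi\|_{L^2}^2\leq1\Big\}.
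\end{equation}
The next statement is the operator form of the key estimate in \cite{Dong,Dong2}.

\begin{proposition}\label{prop:L2}
Let $(\Box-M^2)v=\del_\mu G^\mu+G$ in $\Kcal_T$, and extend $G^\mu,G$ by zero outside $\Kcal_T$. Then
$$
\|v\|_t\lesssim\|v(1)\|_{L^2}+\|r(\del_tv+G^0)(1)\|_{L^2}+\int_1^t\Big(\sum_\mu\|G^\mu\|_{t'}+\|G(t')\|_{-1}\Big)dt' .
$$
Moreover,
\begin{equation}\label{eq:minus}
\|G\|_{-1}\lesssim\min\big\{\|rG\|_{L^2},\ \|G\|_{L^{2n/(n+2)}_xL^2(Y)}\big\}.
\end{equation}
\end{proposition}
\begin{proof}
Inequality \eqref{eq:minus} is dual to \eqref{eq:hardy}. By the spectral theorem, $\Box-M^2$ has propagation speed at most one in $x$. Thus truncating the sources does not change $v$ inside $\Kcal_T$. After one integration by parts, Duhamel's formula becomes
$$
\begin{aligned}
v(t)={}&\cos((t-1)\Lambda)v(1)+\frac{\sin((t-1)\Lambda)}{\Lambda}(\del_tv+G^0)(1)\\
&-\int_1^t\Big(\cos((t-t')\Lambda)G^0+\frac{\sin((t-t')\Lambda)}{\Lambda}(\del_iG^i+G)\Big)dt'.
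\end{aligned}
$$
The sine, the cosine and $\Lambda^{-1}\del_i$ have norm at most one, and the estimate follows.
\end{proof}

\subsection{The pointwise estimates}

\begin{proposition}\label{prop:decay}
Let $(\Box-M^2)v=G$ in $\Kcal_T$, and let $0\leq\delta\leq1$. Suppose that every product $Z^J$ of at most $\kappa$ Lorentz fields and at most $\kappa$ translations satisfies
$$
\|(\del,M)Z^Jv(1)\|_{L^2}+\int\|Z^JG\|_t\,dt+\sup_t\big(\|rZ^JG\|_t+t^{-\delta}\|Z^Jv\|_t\big)\leq B .
$$
Then, in $\Kcal_T$,
$$
\|v\|_Y\lesssim B\,t^\delta(t+r)^{-(n-1)/2},\qquad
\|Mv\|_Y\lesssim B\,t^{\delta/2}(t+r)^{-n/2}.
$$
\end{proposition}
\begin{proof}
Extend each $Z^Jv$ to $t\geq1$ by solving its equation with the source truncated to $\Kcal_T$. The energy inequality gives $\|(\del,M)Z^Jv\|_t\lesssim B$. The energy flux through a graph of slope at most one dominates $\frac12\int\|MZ^Jv\|_Y^2\,dx$. Hence this integral is $O(B^2)$ on each hyperboloid. For $t,r\leq4$ the ordinary Sobolev inequality suffices, so we exclude that region.

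\emph{The bound for $v$.} For $r\geq t/\sqrt2$ use \eqref{eq:sobR} with $l=0$. Otherwise the point lies on some $\Hcal_s$ with $s\geq2$. The one-dimensional Sobolev inequality along rays from the origin gives
$$
\|Z^Jv\|^2_{\Hcal_s}\lesssim\int_{s/2}^s\big(\|Z^Jv\|^2_{\Hcal_{s'}}+\|\del Z^Jv\|^2_{\Hcal_{s'}}\big)ds'\lesssim B^2s^{1+2\delta},
$$
and we apply \eqref{eq:sobH}.

\emph{The bound for $Mv$ when $r<t$.} Combine the flux bound with \eqref{eq:sobH}. We use the cap through the point if $r\leq t/\sqrt2$, and the annulus with $R=r$ otherwise.

\emph{The bound for $Mv$ when $r\geq t$.} Let $v'=Z^Jv$ be one of the derivatives in \eqref{eq:sobR}. Use $\del_t=r^{-1}\omega^i\Omega_i-(t/r)\del_r$ twice, and express the spherical Laplacian by rotations. This gives
$$
M^2v'-\Big(1-\frac{t^2}{r^2}\Big)\del_r^2v'=-Z^JG+O\Big(r^{-1}\|\del v'\|_Y+r^{-1}\sum_Z\|\del Zv'\|_Y\Big).
$$
Pair with $rv'$ and integrate by parts over $\{r\geq t\}$, using a cutoff at radius $R\to\infty$. There is no boundary term at $r=t$. The term with $\|\del_rv'\|_Y^2$ has a favourable sign, and derivatives of the weights contribute $O(\|v'\|_t\|\del v'\|_t)$. Therefore
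$$
\int_{r\geq t}r\|Mv'\|_Y^2\,dx\lesssim\|v'\|_t\Big(\|rZ^JG\|_t+\|\del v'\|_t+\sum_Z\|\del Zv'\|_t\Big)\lesssim B^2t^\delta .
$$
It remains to apply \eqref{eq:sobR} with $l=1$.
\end{proof}

\section{Structure of the quadratic terms}\label{sec:structure}

In this section $\psi$ is a parallel spinor on $Y$ of length one. For a symmetric tensor $k$ on $Y$ and an orthonormal frame $(e_a)$, set
$$
(\Tcal k)_a=\sum_{b\neq c}\nabla_bk_{ca}\,e_b\cdot e_c\cdot\psi .
$$
Taking $k=(h_{ab})$, we define the first order operator
$$
\Bcal U=\big(\Tcal k,\ \dv k,\ \nabla\tr k,\ \nabla h_{\mu A},\ \dd_Y\beta,\ \dd_Y^*\beta\big),
$$
and denote its real formal adjoint by $\Bcal^*$.

\begin{lemma}\label{lem:B}
We have $|\Bcal U|\lesssim|\nabla U|$ and $\|\Bcal U\|_Y\lesssim\|MU\|_Y$.
\end{lemma}
\begin{proof}
Only the second bound for $k$ needs proof. The map $\Psi(k)=\sum k_{ab}\,e_b\cdot\psi\otimes e_a$ is a real isometry. By the local identity of \cite{Wang,DWW}, the twisted Dirac operator $\mathsf D$ satisfies $\mathsf D^2\Psi(k)=\Psi(Lk)$. Now $\mathsf D\Psi(k)=\Tcal k-\psi\otimes\dv k$. These two terms are orthogonal, because $e_b\cdot e_c$ is skew for $b\neq c$. Hence
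$$
\langle Lk,k\rangle=\|\Tcal k\|_Y^2+\|\dv k\|_Y^2 .
$$
Since $L\geq0$ preserves the splitting into trace and trace-free parts, we also have $\|\nabla\tr k\|^2_Y\leq d\,\langle Lk,k\rangle$.
\end{proof}

Call a quadratic expression \emph{good} if it is a sum of terms of the forms
\begin{equation}\label{eq:good}
\del_\mu Q,\qquad\Bcal^*Q,\qquad Q',\qquad\nabla Q'.
\end{equation}
Here $Q$ is any quadratic expression in $(U,DU)$, while $Q'=(U,DU)*(\del U,\Bcal U)$. Contractions are understood in the last term.

\begin{proposition}\label{prop:structure}
The quadratic part of $f$ in \eqref{eq:system} is good.
\end{proposition}
\begin{proof}
\emph{Step 1. The Ricci tensor of $Y$.} Write $\Ric(\gamma+k)=\Ric_1+\Ric_2+\cdots$ in powers of $k$. We claim that $\Ric_2$ is good. The claim is a local identity, so we may take $k$ small and compactly supported.

Identify the orthonormal frames of $\gamma$ and $\gamma'=\gamma+k$ by $(1+\gamma^{-1}k)^{-1/2}$. Let $\psi'$ be the unit $\gamma'$-spinor which corresponds to $\psi$. The difference of the two spin connections is linear in $\nabla k$, with coefficients analytic in $k$. Its first variation is Clifford multiplication by a constant multiple of the two-form $\nabla_{[b}k_{c]a}$; see \cite{BG}. Since $\nabla\psi=0$, we obtain
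$$
\nabla'\psi'=c_0\,\Tcal k+k*\nabla k+\cdots .
$$
This tensor has compact support, so the Schr\"odinger-Lichnerowicz formula gives
$$
\mathcal S(k):=\int_Y\mathrm{Scal}(\gamma')\,dv_{\gamma'}
=4\int_Y\Big(\Big|\sum_a e'_a\cdot\nabla'_{e'_a}\psi'\Big|^2-|\nabla'\psi'|^2\Big)dv_{\gamma'} .
$$
The integrand is a quadratic form in $\nabla'\psi'$, with coefficients depending only on $k$. Hence the quadratic and cubic parts of $\mathcal S$ have the forms
$$
\mathcal S_2=\int_Y\Tcal k*\Tcal k,\qquad\mathcal S_3=\int_Y\Tcal k*k*\nabla k,
$$
with parallel coefficients. The $L^2(\gamma)$ gradient of $\mathcal S_2$ is a contraction of $\nabla\Tcal k$. That of $\mathcal S_3$ is
$$
\Tcal^*(k*\nabla k)+\nabla k*\Tcal k+\nabla(k*\Tcal k),
$$
which is good.

On the other hand, the gradient of $\mathcal S$ is minus the contravariant Einstein tensor of $\gamma'$, multiplied by $dv_{\gamma'}/dv_\gamma$. Let $\mathsf Jk=k-\frac12(\tr k)\gamma$, which is invertible as $d\neq2$. Comparing Taylor coefficients, we find
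$$
\mathsf J\Ric_1=-\operatorname{grad}\mathcal S_2,\qquad
\mathsf J\Ric_2=-\operatorname{grad}\mathcal S_3+k*\Ric_1 .
$$
The term $k*\Ric_1=\nabla(k*\Tcal k)+\nabla k*\Tcal k$ is good. Applying $\mathsf J^{-1}$ gives good terms again, because $\Tcal\mathsf J^{-1}k$ is a linear combination of $\Tcal k$ and $\nabla\tr k$. This proves the claim.

\emph{Step 2. Terms in \eqref{eq:deturck} without Greek indices.} These make up the quadratic part of $-2\Ric(\gamma')+\mathcal L_V\gamma'$, computed on $Y$. There $V=V_1+V_2+\cdots$, with
$$
V_1=\dv k-\tfrac12\nabla\tr k,\qquad V_2=k*\nabla k .
$$
The quadratic part of $\mathcal L_V\gamma'$ is
$$
\mathcal L_{V_2}\gamma+\mathcal L_{V_1}k=-2\dv^*V_2+\nabla k*V_1+\nabla(k*V_1).
$$
It is good, and so is $\Ric_2$ by Step 1.

\emph{Step 3. Terms in \eqref{eq:deturck} with a Greek index.} A component of $Dh$ with a Greek index is a component of $(\del U,\Bcal U)$. This handles $Dh*Dh$.

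In $h^{CE}D_CD_Eh_{AB}$, at least one of $A,B,C,E$ is Greek. Since $\del$ commutes with $\nabla$, the term has the form $h*D(\del U,\Bcal U)$, which is good by the product rule.

The curvature has no Greek components. So in each quadratic curvature term with a Greek index, $R$ is contracted with one of the one-forms $h_{\mu a}$. By the Ricci identity this contraction is a combination of components of $\nabla\nabla h_{\mu a}$. The term is thus of the form $h*\nabla\Bcal U$, and it is good.

\emph{Step 4. The three-form.} The components of $F$ are combinations of those of $(\del U,\Bcal U)$. Hence the quadratic parts of $\mathsf T$ and $\star(F\wedge F)$ are good. The other nonlinear terms in $\Ecal+\dd\lambda$ are
$$
D_A(H^{AB}F_{B\cdots})+g^{-1}*g^{-1}*Dh*F+\dd\big(H^{AB}D_A\beta_{B\cdot\cdot}\big).
$$
The first two have good quadratic parts. In the third, $\dd$ splits into $dx^\mu\wedge\del_\mu$ and $\dd_Y$, and $\dd_Y$ is the adjoint of a component of $\Bcal$.
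\end{proof}

\section{Setting of the bootstrap argument}\label{sec:boot}

\subsection{The bootstrap assumptions}

For a solution of \eqref{eq:system} on $\Kcal_T\times Y$ with $T\geq4$, consider the following functions of $(t,x)$:
$$
\begin{aligned}
e&=\sum_{|I|\leq N}\|(\del,M)Z^IU\|_Y,&
X&=\sum_{|I|\leq N}\ \sum_{j\leq N+1-|I|}\|D^jZ^IU\|_Y,\\
u&=\sum_{|I|\leq N}\|Z^IU\|_{H^1(Y)},&\qquad
W&=\sum_{j+|I|\leq N/2+2}\|D^jZ^IU\|_{L^\infty(Y)} .
\end{aligned}
$$
We assume that, in $\Kcal_T$,
\begin{equation}\label{eq:BA}
\|e\|_t+t^{-\delta}\|u\|_t\leq C_1\eps,\qquad W\leq\eps^{1/2}t^{-1/5}(t+r)^{-1}.
\end{equation}
Here $C_1\geq1$, and $\eps$ is small with $C_1^2\eps^{1/2}\leq1$. In this section the implicit constants do not depend on $C_1$, $\eps$ or $T$.

\begin{proposition}\label{prop:improve}
Under the hypotheses of Theorem \ref{thm:main} and \eqref{eq:BA}, we have
$$
\|e\|_t+t^{-\delta}\|u\|_t\lesssim\eps,\qquad W\lesssim C_1\eps(t+r)^{-6/5}.
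$$
\end{proposition}

We set $\theta=0$ in case (B), and $\theta=\frac12-\frac\delta5$ in case (C).

\subsection{Proof of Proposition \ref{prop:improve}}

We first recover the derivatives along $Y$ from the equation.

\begin{lemma}\label{lem:elliptic}
We have $X\lesssim u+e$, so that $\|X\|_t\lesssim C_1\eps t^\delta$. Moreover,
\begin{equation}\label{eq:f}
\sum_{j+|I|\leq N-1}\|(t+r)D^jZ^If\|_t\lesssim\eps\,t^{-1/5+\delta}.
\end{equation}
\end{lemma}
\begin{proof}
Let $j+|I|\leq N-1$. In each term of $D^jZ^If$, all factors but one have order at most $N/2+2$. Hence $\|D^jZ^If\|_Y\lesssim WX$.

The terms of $X$ with at most one derivative along $Y$ are bounded by $u+e$. For $j\geq2$ and $j+|I|\leq N+1$, ellipticity and \eqref{eq:system} give
$$
\|Z^IU\|_{H^j}\lesssim\|\Box Z^IU\|_{H^{j-2}}+\|Z^If\|_{H^{j-2}}+\|Z^IU\|_Y .
$$
Induction on $j$ yields $X\lesssim u+e+WX$, and the last term is absorbed. Finally \eqref{eq:f} follows from the bound $WX$ and \eqref{eq:BA}.
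\end{proof}

\begin{lemma}[Pointwise estimates]\label{lem:point}
For $j+|I|\leq N/2+d+2$ we have
\begin{equation}\label{eq:point}
\|Z^IU\|_{H^j}\lesssim C_1\eps\,t^\delta(t+r)^{-(n-1)/2},\qquad
\|MZ^IU\|_{H^j}\lesssim C_1\eps\,t^{\delta/2}(t+r)^{-n/2}.
\end{equation}
Consequently $W\lesssim C_1\eps(t+r)^{-6/5}$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:decay} to $v=L^iZ^IU$ with $2i+|I|\leq N/2+d+3$. The additional fields have order $|J|\leq\kappa w+\kappa=N/2-d-6$, so the total order is below $N-1$. By \eqref{eq:small} and Lemma \ref{lem:elliptic}, the hypothesis holds with $B\lesssim C_1\eps$. This proves \eqref{eq:point}.

For $n\geq4$, the Sobolev inequality on $Y$ gives $W\lesssim C_1\eps(t+r)^{-(n-1)/2+\delta}$. For $n=3$, inequality \eqref{eq:nash2} gives $W\lesssim C_1\eps(t+r)^{-1-\theta/2+\delta}$. Both exponents are below $-6/5$.
\end{proof}

\begin{proposition}[Energy estimates on both kinds of slices]\label{prop:energy}
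We have $\|e\|_t\lesssim\eps$, and $\|e\|_{\Hcal_s}\lesssim\eps$ for $1\leq s\leq T$.
\end{proposition}
\begin{proof}
For $|I|\leq N$, the tensor $v=Z^IU$ satisfies
$$
\|(\Box-L)v+H^{AB}D_AD_Bv\|_Y\lesssim WX,
$$
since the commutators contain $D^2Z^{I'}U$ only for $|I'|\leq N-1$. Let $1\leq s\leq T$ and $1\leq\tau\leq2s$. Pair with $\del_tv$ and integrate over $\Kcal_s\cap\{t\leq\tau\}$. The upper boundary $S$ of this region is uniformly spacelike, and $t\simeq\tau$ on it. Integrating the term with $H$ by parts produces bulk and boundary terms of size $W\|Dv\|_Y^2$. Thus
$$
\int_Se^2\,dx\lesssim\eps^2+\int_SW(e^2+u^2)\,dx+\int_1^\tau\eps^{1/2}t^{-6/5}\|X\|_t^2\,dt .
$$
The last integral is $O(\eps^2)$. We have $u\lesssim e+\sum\|Z^IU\|_Y$, and integration in $t$ gives
$$
\int_S\|Z^IU\|_Y^2\,dx\lesssim\eps^2+\int_1^\tau\|u\|_t\|e\|_t\,dt\lesssim(C_1\eps)^2\tau^{1+\delta}.
$$
Since $W\lesssim\eps^{1/2}\tau^{-6/5}$ on $S$, we conclude that $\int_Se^2dx\lesssim\eps^2$. Take $s=T$ for the flat slices, and $\tau=2s$ for the caps.
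\end{proof}

The remaining estimate is the only one which uses Section \ref{sec:structure}.

\begin{proposition}[The mass independent $L^2$ estimate]\label{prop:L2NL}
We have $\|u\|_t\lesssim\eps t^\delta$.
\end{proposition}
\begin{proof}
Let $P=\exp(-L)$. By the spectral theorem, $\|v\|_{H^1}\lesssim\|Mv\|_Y+\|Pv\|_Y$. In view of Proposition \ref{prop:energy}, it suffices to estimate $PZ^IU$ for $|I|\leq N$. We apply Proposition \ref{prop:L2} to
$$
(\Box-L)PZ^IU=PZ^If .
$$
Note that $P\nabla^j$ is bounded on $L^2(Y)$ for each $j$.

\emph{Step 1. Terms with an integrable bound.} A term $\del_\mu G^\mu$ with $\|G^\mu\|_Y\lesssim WX$ contributes at most
$$
\|rWX\|_{t=1}+\int\|WX\|_t\,dt\lesssim\eps .
$$
So does a term $P\Bcal^*G$ with $\|G\|_Y\lesssim WX$, because Lemma \ref{lem:B} gives $\|P\Bcal^*G\|_{-1}\lesssim\|G\|_{L^2}$.

By \eqref{eq:system}, the terms of $f$ of degree at least three are at least cubic in $(U,DU)$, or are first derivatives of such terms. Those not already treated are handled by \eqref{eq:minus} and
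$$
\|rW^2X\|_t\lesssim\eps\,t^{-7/5+\delta}.
$$
The bound $\|rWX\|_t\lesssim\eps$ disposes of all remaining terms for $t\leq4$.

\emph{Step 2. Case (A).} By \eqref{eq:system}, the remaining source $G$ satisfies $\|G\|_Y\lesssim WX$. We have $\|W\|_t\lesssim\|X\|_t\lesssim C_1\eps$ and $W\lesssim C_1\eps t^{-(n-1)/2}$. Interpolation and \eqref{eq:minus} give
$$
\|G\|_{-1}\lesssim\|W\|_{L^n_x}\|X\|_t\lesssim(C_1\eps)^2\,t^{-\frac{(n-1)(n-2)}{2n}}\lesssim\eps\,t^{-6/5}.
$$
This completes case (A).

\emph{Step 3. Reduction in cases (B) and (C).} By Proposition \ref{prop:structure}, it remains to treat
$$
P\nabla^j\big((U_1,DU_1)*(\del U_2,\Bcal U_2)\big),\qquad U_i=Z^{I_i}U,\quad|I_1|+|I_2|\leq N,\quad j\leq1.
$$
Write $U_{\rm lo}$ for any $Z^JU$ with $|J|\leq N/2+1$, and $U_{\rm hi}$ for any $Z^JU$ with $|J|\leq N$. Up to divergences covered by Step 1, and allowing $j\leq2$, each product reduces to the types
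\begin{equation}\label{eq:types}
(U_{\rm lo},\nabla U_{\rm lo})*(\del U_{\rm hi},\Bcal U_{\rm hi}),\qquad
(U_{\rm hi},\nabla U_{\rm hi})*\Bcal U_{\rm lo}.
\end{equation}
This is clear if $|I_1|\leq N/2$. Otherwise $|I_2|\leq N/2$. If the first factor is $\del U_1$, we exchange the two factors. The only products then left outside \eqref{eq:types} are rewritten as
$$
\begin{aligned}
U_1\otimes\del U_2&=\del(U_1\otimes U_2)-\del U_1\otimes U_2,\\
\nabla U_1\otimes\del U_2&=\del(\nabla U_1\otimes U_2)-\nabla(\del U_1\otimes U_2)+\del U_1\otimes\nabla U_2 .
\end{aligned}
$$

Let $G$ be $P\nabla^j$ applied to a product \eqref{eq:types}. Put
$$
u_0=\sum\|U_{\rm lo}\|_{H^1},\qquad m_0=\sum\|MU_{\rm lo}\|_Y,\qquad
\Phi=u_0^{1-\theta}m_0^\theta\,e+m_0\,u^{1-\theta}e^\theta .
$$
We claim that at each $(t,x)$
\begin{equation}\label{eq:tri}
|\langle G,\varphi\rangle|\lesssim\Phi\,\|\varphi\|_Y^{1-\theta}\|M\varphi\|_Y^\theta .
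\end{equation}
Move $P\nabla^j$ onto $\varphi$, and estimate the second factor of \eqref{eq:types} in $L^2(Y)$ by Lemma \ref{lem:B}. In case (B), put the first factor in $L^2$ and $\nabla^jP\varphi$ in $L^\infty$. In case (C), do the same if the first factor is a gradient. If it is not, put it in $L^{2d/(d-2)}$ and $\nabla^jP\varphi$ in $L^d$. Then \eqref{eq:nash} and \eqref{eq:nash2} give \eqref{eq:tri}.

From now on $\varphi$ is a test function as in \eqref{eq:dual}.

\emph{Step 4. The region $r\geq t/\sqrt2$.} The Sobolev inequality on spheres gives $u_0\lesssim\|u\|_\omega$ and $m_0\lesssim\|e\|_\omega$. By \eqref{eq:point} we also have $m_0\lesssim C_1\eps t^{(\delta-n)/2}$. Therefore
$$
\|\Phi\|_\omega\lesssim\big(C_1\eps t^{(\delta-n)/2}\big)^\theta\|u\|_\omega^{1-\theta}\|e\|_\omega .
$$
In this region \eqref{eq:hardy} gives $\|\varphi\|_\omega\lesssim t^{-(n-2)/2}$. We integrate \eqref{eq:tri} and apply H\"older's inequality, first in $\omega$ and then in $r$:
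$$
\begin{aligned}
\|\mathbf 1_{r\geq t/\sqrt2}\,G\|_{-1}
&\lesssim\big(C_1\eps t^{(\delta-n)/2}\big)^\theta\,t^{-(1-\theta)(n-2)/2}\,\|u\|_t^{1-\theta}\|e\|_t\\
&\lesssim(C_1\eps)^2\,t^{-1+b},\qquad b:=2-\frac n2-\theta+\delta\Big(1-\frac\theta2\Big).
\end{aligned}
$$
In case (B), $b=\delta$. In case (C), $b=\delta(\frac65-\frac\theta2)\leq\delta$. As $\delta>0$, the time integral is $O(\eps t^\delta)$.

\emph{Step 5. The region $r\leq t/\sqrt2$.} Hardy's inequality and \eqref{eq:tri} give
$$
\|\mathbf 1_{r\leq t/\sqrt2}\,G\|_{-1}\lesssim t^{1-\theta}\|\mathbf 1_{r\leq t/\sqrt2}\,\Phi\|_t .
$$
We estimate $\Phi$ on the caps. By \eqref{eq:sobH}, we have $u_0\lesssim s^{-n/2}\|u\|_{\Hcal_s}$ and $m_0\lesssim s^{-n/2}\|e\|_{\Hcal_s}$ on $\Hcal_s$. Proposition \ref{prop:energy} then yields
$$
\|\Phi\|_{\Hcal_s}\lesssim\eps^{1+\theta}s^{-n/2}\|u\|_{\Hcal_s}^{1-\theta}.
$$
For $\tau\geq4$, the flat bound in \eqref{eq:BA} controls the last norm on average:
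$$
\int_{\tau/2\leq s\leq\min(2\tau,T)}\|u\|^2_{\Hcal_s}\,ds\lesssim(C_1\eps)^2\tau^{1+2\delta}.
$$
Use the Cauchy-Schwarz inequality in $t$, change variables from $t$ to $s$, and use H\"older's inequality in $s$. The result is
$$
\int_\tau^{2\tau}\|\mathbf 1_{r\leq t/\sqrt2}\,G\|_{-1}\,dt
\lesssim(C_1\eps)^2\,\tau^{2-\frac n2-\theta+\delta(1-\theta)}\lesssim\eps\,\tau^\delta .
$$
Summing over dyadic $\tau\leq t$ gives $O(\eps t^\delta)$. Finally, the data terms in Proposition \ref{prop:L2} are $O(\eps)$ by \eqref{eq:small}.
\end{proof}

Lemma \ref{lem:point} and Propositions \ref{prop:energy} and \ref{prop:L2NL} together prove Proposition \ref{prop:improve}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Global existence and completeness}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For small $\eps$, the local theory for \eqref{eq:system} and its commuted equations gives a solution on $\Kcal_4\times Y$ with $\|X\|_t\lesssim\eps$. By the Sobolev inequality and \eqref{eq:sobR}, $W\lesssim\eps(1+r)^{-1}$ there. Choose $C_1$ large and then $\eps_0$ small. Then \eqref{eq:BA} holds strictly for $T=4$, and whenever it holds, Proposition \ref{prop:improve} improves it by a factor of two.

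Under \eqref{eq:BA}, $U$ is small in $C^2$, and the upper boundary of $\Kcal_T\times Y$ is uniformly spacelike for $g$. So the solution continues beyond that boundary, and the quantities in \eqref{eq:BA} vary continuously with $T$. It follows that the solution is global and that \eqref{eq:BA} holds for all $T$. By Lemma \ref{lem:gauge} it solves \eqref{eq:model}.

Since $\|\Pi_mU\|_{H^d}\lesssim\min\{\|U\|_{H^d},\,m^{-1}\|MU\|_{H^d}\}$, estimate \eqref{eq:unified} follows from \eqref{eq:point}. The bound on $|U|+|DU|$ is contained in that on $W$. By \eqref{eq:f} we have $f\in L^1_tL^2$, so Duhamel's formula gives convergence to a linear solution in the energy norm.

Let $p$ be the velocity of a future inextendible causal geodesic, with affine parameter $\sigma$. Then $E=-g(\del_t,p)\simeq dt/d\sigma\simeq|p|$, and
$$
\frac{dE}{d\sigma}=-\frac12(\del_th)(p,p),\qquad\text{so}\qquad\Big|\frac{d\log E}{dt}\Big|\lesssim\eps t^{-6/5}.
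$$
Thus $|p|$ is bounded. As $Y$ is complete, the geodesic stays in a compact subset of the tangent bundle while $\sigma$ is bounded. It is therefore complete.
\end{proof}

\subsection{Two examples with $n=3$}

\begin{proposition}\label{prop:examples}
The Bryant-Salamon $G_2$ metric on $S^3\times\RR^4$ and the resolved conifold satisfy (C).
\end{proposition}
\begin{proof}
Both spaces have a parallel spinor and are asymptotically conical. Let $\rho\geq1$ be a radius function and $\Sigma$ the link. Acting on the parallel forms which define the $G_2$ or $SU(3)$ structure embeds the symmetric tensors into $\Lambda^2\oplus\Lambda^3$. This embedding is parallel and commutes with $L$. So it suffices to treat $p$-forms $\alpha$ with $p\leq3$, for which $\|M\alpha\|_Y=\|(\dd+\dd^*)\alpha\|_Y$. The argument uses standard Hodge theory on such spaces; compare \cite{FHN}.

\emph{Step 1. Reduction to a weighted estimate.} Suppose that compactly supported $p$-forms satisfy
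\begin{equation}\label{eq:weighted}
\|\rho^{-\theta}\alpha\|_Y\lesssim\|\rho^{1-\theta}(\dd+\dd^*)\alpha\|_Y .
\end{equation}
Cutting off at $\rho\simeq R\geq1$, we get
$$
\|\rho^{-1}\alpha\|_Y\lesssim R^{1-\theta}\|M\alpha\|_Y+R^{-\theta}\|\alpha\|_Y .
$$
The curvature is $O(\rho^{-2})$, so $\|\nabla\alpha\|_Y\lesssim\|M\alpha\|_Y+\|\rho^{-1}\alpha\|_Y$. Optimising in $R$ and using the Euclidean-type Sobolev inequality on $Y$, we obtain \eqref{eq:nash} for this $\theta$, and hence for all smaller ones.

By \cite{LMO}, outside a discrete set of $\theta$, the operator $\dd+\dd^*$ is Fredholm between the weighted spaces corresponding to \eqref{eq:weighted}. For such $\theta$, inequality \eqref{eq:weighted} holds provided every closed and coclosed $p$-form $\alpha\in\rho^\theta L^2$ vanishes. We check this for $0<\theta<1/2$.

\emph{Step 2. The kernel.} By \cite{HHM}, the $L^2$ harmonic $p$-forms are given by $H^p_c(Y)$ if $p<d/2$, and by the image of $H^p_c(Y)$ in $H^p(Y)$ if $p=d/2$. Our spaces retract onto $S^3$ and $S^2$ respectively, so these groups vanish for $p\leq3$.

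If $\alpha\notin L^2$, its leading asymptotic term is a power of $\log\rho$ times a non-zero closed and coclosed form on the cone,
$$
\rho^{\ell+p}\big(\rho^{-1}\dd\rho\wedge a+a'\big),\qquad -d/2\leq\ell<\theta-d/2 .
$$
On $\Sigma$ this means
$$
\dd a=(\ell+p)a',\qquad\dd^*a'=(\ell+d-p)a,\qquad\dd^*a=0,\qquad\dd a'=0 .
$$
Hence $(\ell+p)\|a'\|^2=(\ell+d-p)\|a\|^2$. For $p<d/2$ the two coefficients have opposite signs, which is a contradiction.

There remains the conifold with $p=3$. If $\ell=-3$, then $a$ and $a'$ are harmonic. Since $H^3(Y)=0$, both $\alpha$ and $\star\alpha$ are exact. Restricting them to the level sets of $\rho$ and letting $\rho\to\infty$ gives $a'=\star a=0$. If $\ell>-3$, then $a$ is a coexact eigenform of degree two with eigenvalue $(\ell+3)^2\in(0,1/4)$. We now exclude this.

\emph{Step 3. The link of the conifold.} The link is a circle bundle over $S^2\times S^2$, where each factor has curvature $6$. The fibres have length $4\pi/3$ and are generated by a unit Killing field $\xi$. The differential of the dual form $\xi^\flat$ is twice the K\"ahler form of the base.

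We may assume $\star\dd a=i\mu a$ with $0<|\mu|<1/2$, and $\mathcal L_\xi a=iqa$ with $q\in\frac32\mathbb Z$. Cartan's formula and $\dd^*a=0$ give $|q|\leq|\mu|$, so $q=0$. Thus $a=\xi^\flat\wedge a_1+a_2$ with forms $a_1,a_2$ on the base. If $J$ is its complex structure, the equation becomes
$$
i\mu a_2=\pm\star\dd a_1,\qquad\dd^*\dd a_1=\mu^2a_1\pm2i\mu Ja_1 .
$$
Split $a_1=a_e+a_c$ into exact and coexact parts. Since $Ja_e$ is coexact, the exact part of the second equation gives $|\mu|\|a_e\|\leq2\|a_c\|$. The lowest eigenvalue on one-forms of the base is $12$. Pairing the same equation with $a_c$, we obtain
$$
12\|a_c\|^2\leq(\mu^2+2|\mu|+4)\|a_c\|^2 .
$$
Hence $a_c=0$, and then $a=0$, a contradiction.
\end{proof}

\subsection{Construction of initial data}

We finally show that \eqref{eq:small} is compatible with the constraints. Compactly supported tensors which are trace free and divergence free form an infinite-dimensional space \cite{Delay}, and each of them gives rise to data.

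\begin{proposition}\label{prop:data}
Let $n\geq3$. Suppose balls of radius $R\geq1$ about a fixed point of $Y$ have volume $\gtrsim R^{d'}$, where $n+3d'>12$. Let $\Theta$ be a smooth, compactly supported, trace-free and divergence-free symmetric tensor on $\RR^n\times Y$. For small $\tau$ there are admissible vacuum data with second fundamental form $\tau\phi^{-2}\Theta$, $\phi=1+O(\tau^2)$, which satisfy \eqref{eq:small} with $\eps=O(|\tau|)$.
\end{proposition}

This includes the multi-Taub-NUT spaces ($d'=3$) for $n\geq4$, and all asymptotically conical spaces ($d'=d$) for $n\geq3$.

\begin{proof}
Let $l=n+d$, and let $g_0$ be the product metric on $\RR^n\times Y$. Write $R$ for one plus the distance to a fixed point, and $\mathsf V(R)\gtrsim R^{n+d'}$ for the volume of the ball of radius $R$. For the metric $\phi^{4/(l-2)}g_0$ and the stated second fundamental form, the constraints reduce to
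$$
-\Delta_{g_0}\phi=\frac{l-2}{4(l-1)}\,\tau^2|\Theta|^2\phi^{-\frac{3l-2}{l-2}} .
$$
By \cite{LY}, the Green function is bounded at large distance by a multiple of $\int_R^\infty s\,\mathsf V(s)^{-1}ds\lesssim R^2/\mathsf V(R)$. The contraction principle therefore gives a solution with $0\leq\phi-1\lesssim\tau^2R^2/\mathsf V$.

Outside the support of $\Theta$, the functions $\del_x^\alpha\phi$ are harmonic. The gradient estimate of \cite{CY} and local elliptic estimates give, for derivatives $D$ tangent to the slice,
\begin{equation}\label{eq:phi}
|D^j\del_x^\alpha(\phi-1)|\lesssim\tau^2R^{2-|\alpha|}/\mathsf V,\qquad|D^{j+1}\phi|\lesssim\tau^2R/\mathsf V .
\end{equation}

At $t=1$ take $g=-\phi^{-4}dt^2+\phi^{4/(l-2)}g_0$. Determine $\del_tg$ from the second fundamental form and from $V=0$. With this lapse the static metric already satisfies $V=0$, so $\del_tg$ is $O(|\tau|)$ and vanishes outside the support of $\Theta$.

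The curvature terms in \eqref{eq:deturck} vanish at $t=1$, because $g^{ab}$ is a multiple of $\gamma^{ab}$ and $\gamma$ is Ricci-flat. Outside the support of $\Theta$, harmonicity of $\phi$ then shows that $\del_t^2g$ is quadratic in $D\phi$. Differentiating the equation repeatedly in $t$, we find
$$
|D^j\del_t^ih|\lesssim|\tau|R^2/\mathsf V^2,\qquad i\geq1 .
$$

At $t=1$, $Z^Ih$ is a sum of derivatives $\del^\alpha h$ with polynomial coefficients of degree at most $\min(|\alpha|,2\kappa)$. Use the last bound for terms containing a time derivative, and \eqref{eq:phi} for the others. The square of the left side of \eqref{eq:small} is then bounded by a multiple of
$$
\tau^2\sum_{R\ \mathrm{dyadic}}\big(R^{4\kappa+6}\,\mathsf V^{-3}+R^4\,\mathsf V^{-1}\big).
$$
This series converges, since $4\kappa+6\leq2n+12<3(n+d')$.
\end{proof}

\end{document}
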